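\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\LE}{\operatorname{L}}
\newcommand{\Er}{\operatorname{Er}}
\newcommand{\SLE}{\operatorname{SLE}}

\title{Sharp growth asymptotics for planar loop-erased random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
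We show that the expected number of steps of a planar loop-erased random walk run to distance $n$ is asymptotic to $cn^{5/4}$, with a power-law error, for every irreducible mean zero lattice walk with $2+\delta$ moments. The steps need not be bounded or symmetric. With a weaker error term, it is enough to assume a power of a logarithm more than finite variance. The proof is a direct comparison with simple random walk. It also gives convergence to $\SLE_2$ in the natural parametrization for all these walks.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Run a random walk $S$ on a two-dimensional lattice $\Lambda\subset\R^2$ from the origin until it leaves $nD$, where $D$ is a bounded domain containing the origin, and erase its loops in the order in which they form. The result is a loop-erased random walk (LERW). We write $\Gr_D(n)$ for its expected number of steps, and $\Gr(n)$ when $D$ is the unit disc.

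Kenyon \cite{Ken} proved that $\Gr(n)=n^{5/4+o(1)}$ for simple random walk on $\Z^2$. Masson \cite{Mas} extended this to irreducible symmetric walks with bounded steps. For simple random walk much more is now known. The work of Barlow and Masson \cite{BM} and of Lawler \cite{Law14} determines $\Gr(n)$ up to constants. Bene\v{s}, Lawler and Viklund \cite{BLV} found sharp asymptotics for the probability that a chordal LERW uses a given edge. Lawler and Viklund \cite{LV,LVr} deduced that LERW converges to $\SLE_2$ in the natural parametrization, which gives a limit for the normalized length, without a rate.

These sharper results rest on a combinatorial identity that uses planarity, and it is lost once the walk can jump over its own path. As far as we know, the logarithmic asymptotics of \cite{Mas} have remained the best result for general step distributions. There are universality theorems for the \emph{shape} of LERW, due to Yadin and Yehudayoff \cite{YY} on planar graphs, following Lawler, Schramm and Werner \cite{LSW}, and to Cai, Croydon, Li and Shiraishi \cite{CCLS} in three dimensions. As is pointed out in \cite{CCLS}, such theorems do not determine the number of steps.

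We prove sharp asymptotics for a class of walks much larger than that of \cite{Mas}. Throughout, $\psi$ is one of the functions
\[
\psi(r)=(1+r)^\delta\quad(0<\delta\le1),\qquad \psi(r)=\log^p(e+r)\quad(p\ge p_0),
\]
where $p_0$ is an absolute constant fixed in Section \ref{constants}. A \emph{smooth domain} is a bounded simply connected domain with $C^\infty$ boundary that contains the origin.

\begin{thm}\label{main}
There is an absolute constant $u>0$ such that the following holds. Let $S$ be an irreducible random walk on $\Lambda$ whose step $X$ has mean zero, covariance matrix $\Gamma$, and $\EE[|X|^2\psi(|X|)]<\infty$. Then for every smooth domain $D$,
\[
\Gr_D(n)=c_S\,\Phi(\Gamma^{-1/2}D)\,n^{5/4}\left[1+O(\psi(n)^{-u})\right].
\]
Here $c_S\in(0,\infty)$ depends only on the walk, and $\Phi$ is a positive function of the domain that does not depend on the walk.
\end{thm}

In particular, $\Gr(n)=cn^{5/4}[1+O(n^{-u})]$ for every walk considered in \cite{Mas}. The error term appears to be new even for simple random walk.

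The same method compares the paths themselves. A superscript $\circ$ always refers to simple random walk $S^\circ$ on $\Z^2$. Paths are extended to real times by linear interpolation, and $|\eta|$ is the number of steps of $\eta$.

\begin{thm}\label{natural}
In the setting of Theorem \ref{main}, suppose that $\Gamma$ is a multiple of the identity, and let $\kappa=\lim_n\Gr(n)/\Gr^\circ(n)$. The LERWs $\eta$ and $\eta^\circ$ in $nD$ can be coupled so that, with probability at least $1-C\psi(n)^{-u}$, there is an increasing bijection $\theta:[0,|\eta^\circ|]\to[0,|\eta|]$ with
\[
\sup_t|\eta(\theta(t))-\eta^\circ(t)|\le C\psi(n)^{-u}n,\qquad \sup_t|\theta(t)-\kappa t|\le C\psi(n)^{-u}n^{5/4}.
\]
\end{thm}

These two suprema make up the metric used in \cite{LVr}. Together with the main theorem of that paper, this shows that if $\partial D$ is analytic, then for a suitable $c$ the curve $n^{-1}\eta(cn^{5/4}\,\cdot)$ converges in law to the time reversal of radial $\SLE_2$, started from harmonic measure and parametrized by Minkowski content. (The lattice domain in \cite{LVr} omits some points within bounded distance of the boundary. This makes no difference to our proofs.)

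We expect that $\Gr(n)\sim cn^{5/4}$ for every irreducible mean zero walk of finite variance, but we do not prove this. Our argument matches two walks in total variation on a set that must contain at least a power of $\log n$ points, and the logarithmic moment pays for this. We have not tried to optimize $p_0$ or $u$.

\subsection{Outline of the proof of Theorem \ref{main}}

Watch $S$ and $S^\circ$ only when they visit a sparse net. The resulting Markov chains are determined by the Green's functions on the net. After a rescaling and an adjustment of the diagonal, these two matrices are nearly equal. The chains can therefore be coupled to have the \emph{same} loop-erasure, which we call the skeleton (Proposition \ref{net}).

Each LERW is recovered by filling in the skeleton with independent excursions and erasing the remaining loops, in any order we like. This principle of partial loop-erasure is due to Cao \cite{Cao}, who used it to construct scaling limits on resistance spaces. The remaining loops are small, so the length of $\eta$ is a sum of local contributions. We show that these contributions can be generated locally from $\eta^\circ$ (Proposition \ref{couple}). By Lawler's theorem on the two-sided LERW \cite{Law20}, the local statistics of $\eta^\circ$ hardly depend on the domain. It follows that
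\[
\Gr_D(t)/\Gr_D^\circ(t)\ \text{ is nearly constant for } n\le t\le 2n .
\]

We need the errors to be small compared with $\Gr(n)$, whose size we do not know in advance. For this we bound lengths by the height of the last-exit tree of the walk. The height is subadditive in time, so it has exponential tails for any step distribution. The errors are then summable over dyadic scales, and the ratio converges to a positive limit. Finally, comparing simple random walk with a dilated copy of itself shows that $n^{-5/4}\Gr_D^\circ(n)$ converges.

The plan of combining a quantitative comparison between scales with a decoupling estimate is also that of Li and Shiraishi \cite{LS} for simple random walk on $\Z^3$. There the comparison comes from Kozma's interpolation between graphs \cite{Koz}.

\subsection{Structure of the paper}

Section \ref{background} fixes notation and states the results about simple random walk that we use. Section \ref{rw} contains the estimates for random walks and the coupling on the net. In Section \ref{lerw} we prove a priori bounds on the length and construct the local coupling of the two LERWs. Both theorems are proved in Section \ref{growth}.

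\section{Definitions and background}\label{background}

\subsection{Random walks}

The walk $S$ satisfies the hypotheses of Theorem \ref{main}. Unless we say otherwise, its covariance matrix is a multiple of the identity. We write $B(x,r)$ for an open disc, or for its intersection with the lattice. The exit time from $A$ is $\sigma_A$, and the Green's function of $A$ is $G_A$. The central limit theorem and its local version \cite{Spi} give, for $r,t\ge1$,
\begin{equation}\label{basic}
\sup_y\PP\{S_t=y\}\le C/t,\qquad \PP\{\sigma_{B(0,r)}>tr^2\}\le Ce^{-ct}.
\end{equation}
By comparing expected numbers of visits, they also give, for large $r$,
\begin{equation}\label{hit}
\PP^y\{S\text{ visits $0$ by time }r^2\}\ge c/\log r,\qquad |y|\le10r .
\end{equation}
The moment assumption enters only through
\begin{equation}\label{moment}
\EE\left[|X|^2\min(1,|X|/r)\right]\le C/\psi(r).
\end{equation}

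\subsection{Constants and scales}\label{constants}

The parameter $n$ is a large real number, and $\ell=\log n$. Multiplicative constants may depend on $S$, $\psi$ and $D$. Constants in exponents, as in $\ell^C$, are absolute. An event has \emph{overwhelming probability} if the probability of its complement decays faster than every power of $n$.

Let $M$ be a large absolute constant, put $p_0=M^{11}$, and define
\[
\eps_j=\psi(n)^{-M^{j-11}},\qquad r_j=\eps_jn,\qquad 1\le j\le11 .
\]
Thus $\eps_{j+1}=\eps_j^M$, $\eps_{11}=1/\psi(n)$ and $\eps_1\le\ell^{-M}$. None of the exponents $c,C$ below depends on $M$. We may therefore take $M$ so large that, for all of them and for large $n$,
\begin{equation}\label{rule}
C\ell^C\eps_j^{-C}\eps_{j+1}^c\le\eps_j^{100}.
\end{equation}
We use this without further comment. The scales have the following roles.
\begin{center}
\begin{tabular}{ll}
$r_1,r_2$ & used for Theorem \ref{natural}\\
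$r_3,r_4,r_5$ & radii at which $\eta^\circ$ is cut around a cell\\
$r_6,\ r_7$ & side of a cell, and width of its margin\\
$r_8$ & bound on the loops that remain once the skeleton is fixed\\
$r_9$ & bound on the excursions between net points\\
$r_{10}$ & spacing of the net
\end{tabular}
\end{center}
We put $s=\lceil r_{10}\rceil$, and note that $s\ge n^{3/4}$.

Given a smooth domain $D$, a \emph{domain of size $n$} is a set $\cD=tD-x$ with $n\le t\le2n$ and $B(0,r_1)\subset\cD$. All estimates are uniform over such domains. We write $A=\cD\cap\Lambda$ and $A^\circ=\cD\cap\Z^2$. The exit time from $\cD$ is $\sigma$, and $\eta,\eta^\circ$ are the LERWs from the origin in $\cD$. We write $|\eta\cap B|$ for the number of points of $\eta$ in $B$, not counting its last point.

\subsection{Partial loop-erasure}

Consider a Markov chain with transition probabilities $p(x,y)$, and a finite set $A$ that it leaves almost surely. The weight $p(\omega)$ of a path is the product of its transition probabilities. The loop measure $m$ gives mass $p(l)/|l|$ to each rooted loop $l$ with at least one step. If $B\cap A=\{b_1,\dots,b_k\}$, listed in any order, then \cite[Chapter 9]{LL}
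\begin{equation}\label{F}
F_B(A):=\prod_{j=1}^kG_{A\setminus\{b_1,\dots,b_{j-1}\}}(b_j,b_j)=\exp m\{l\subset A:l\cap B\ne\emptyset\}.
\end{equation}
In particular $F_{B\cup B'}(A)=F_B(A)F_{B'}(A\setminus B)$.

Let $V\subset A$. The \emph{trace} of a path on $V$ is the sequence of its visits to $V$. The path is \emph{$V$-simple} if its trace has no repetitions. The partial loop-erasure $\LE_V$ follows a path and, on arriving at a point of $V$, skips ahead to the last visit to that point. Thus $\LE=\LE_A$ is the usual loop-erasure. The preimages of a $V$-simple path $\omega$ are obtained by inserting, at each point of $\omega\cap V$, a loop in $A$ that avoids the earlier points of $\omega\cap V$. Their total weight is
\begin{equation}\label{mu}
\mu_V(\omega)=p(\omega)F_{\omega\cap V}(A).
\end{equation}
So $\mu_V$ is the law of $\LE_V$ applied to the chain stopped on leaving $A$.

The trace of this partially erased path on $V$ is its \emph{skeleton}. It is the loop-erasure of the trace of the chain. The pieces of a path between consecutive visits to $V$, and from the last visit to $A^c$, are its \emph{excursions}. By \eqref{mu}, under $\mu_V$ the excursions are independent given the skeleton, and each has law proportional to $p$.

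Let $\Er_v$ delete the part of a path between its first and last visits to $v$. For a finite set $W$, let $\Er_W$ apply $\Er_v$ for all $v\in W$ in lexicographic order. The next lemma is a form of the main combinatorial result of \cite{Cao}.

\begin{lemma}\label{erase}
For $W\subset A$, the image of $\mu_V$ under $\Er_W$ is $\mu_{V\cup W}$.
\end{lemma}

\begin{proof}
It suffices to treat one point $v\notin V$. Let $\omega$ be $(V\cup\{v\})$-simple. If $v\notin\omega$ there is nothing to check. Otherwise put $A'=A\setminus(\omega\cap V)$. The preimages of $\omega$ are obtained by inserting at $v$ a $V$-simple loop $l$ in $A'$, so their total mass is $\mu_V(\omega)\sum_lp(l)F_{l\cap V}(A')$. By \eqref{mu}, applied to paths from $v$ to $v$ in $A'$, the sum equals $G_{A'}(v,v)$.
\end{proof}

\subsection{Two results for simple random walk}

\begin{thm}[\cite{BM,Law14}]\label{srwlength}
The expected length of $\LE(S^\circ[0,\sigma_A])$ is at most $Cr^{5/4}$ if $A\subset\Z^2$ is simply connected and has diameter at most $r$, where $r\ge1$. It is at least $cr^{5/4}$ if $A\supset B(0,r)$.
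\end{thm}

Theorems 1.1 and 1.2 of \cite{BM} reduce both bounds to $\Gr^\circ(r)\asymp r^{5/4}$. That estimate follows from \cite{BM,Law14}; see also \cite[Section 6]{LV}.

For distinct boundary points $x,y$ of $A\subset\Z^2$, the LERW from $x$ to $y$ in $A$ has law proportional to $p(\gamma)F_\gamma(A)$.

\begin{thm}[Lawler {\cite[Theorem 1]{Law20}}]\label{twosided}
There are $\alpha>0$ and numbers $\hat p(\zeta)\ge0$, indexed by the self-avoiding paths $\zeta$ through the origin, with the following property. Suppose that $\zeta\subset B(0,r)$, that $r'\ge Cr$, and that $A\supset B(0,r')$ is simply connected. Conditioned to visit the origin, the LERW from $x$ to $y$ in $A$ contains $\zeta$ as a subpath with probability
\[
\hat p(\zeta)\left[1+O((r/r')^\alpha)\right],
\]
uniformly in $\zeta,A,x,y$.
\end{thm}

\section{Some results for random walks}\label{rw}

\subsection{Green's function estimates}

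Let $\varphi$ be the characteristic function of $X$. Define the potential kernel by
\[
a(x)=\int\frac{1-e^{-i\theta\cdot x}}{1-\varphi(\theta)}\,d\theta,
\]
where $d\theta$ is normalized Haar measure on the torus dual to $\Lambda$. Then $a(0)=0$ and $\EE[a(x-X)]-a(x)=\ind\{x=0\}$. Expansions of the following kind are classical \cite{Spi,FU}. We give a proof that covers both choices of $\psi$.

\begin{lemma}\label{kernel}
There are $\beta>0$ and $k\in\R$ such that $a(x)=\beta(\log|x|+k)+O(\psi(|x|)^{-1/2})$.
\end{lemma}

\begin{proof}
Write $\Gamma=2\varsigma I$. By Taylor's theorem and \eqref{moment}, near the origin
\[
1-\varphi(\theta)=\varsigma|\theta|^2+O\!\left(\frac{|\theta|^2}{\psi(1/|\theta|)}\right),\qquad
\nabla\varphi(\theta)=-2\varsigma\theta+O\!\left(\frac{|\theta|}{\psi(1/|\theta|)}\right).
\]
By irreducibility, $\varphi\ne1$ elsewhere. Let $\chi$ be a smooth radial cutoff at the origin, and put $\mathcal R=(1-\varphi)^{-1}-\chi/(\varsigma|\theta|^2)$. Then $|\mathcal R|\le C|\theta|^{-2}/\psi(1/|\theta|)$ and $|\nabla\mathcal R|\le C|\theta|^{-3}$.

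The term containing $\chi$ contributes $\beta\log|x|+\text{const}+O(1/|x|)$ to $a(x)$. The integral of $\mathcal R$ is a finite constant. Finally, splitting the integral at $|\theta|=|x|^{-1/2}$ gives
\[
2\left|\int e^{-i\theta\cdot x}\mathcal R\,d\theta\right|\le\int\left|\mathcal R(\theta)-\mathcal R\Big(\theta+\frac{\pi x}{|x|^2}\Big)\right|d\theta
\le C\int_{\sqrt{|x|}/2}^\infty\frac{dt}{t\psi(t)}+\frac{C}{\sqrt{|x|}},
\]
which is $O(\psi(|x|)^{-1/2})$.
\end{proof}

For $y\in\cD$, let $H_y$ be the harmonic function in $\cD$ with boundary values $\log|\cdot-y|$. Put $\mathfrak g(x,y)=H_y(x)-\log|x-y|$ for $x\ne y$, and $\mathfrak g(y,y)=H_y(y)$.

\begin{lemma}\label{green}
Suppose that $x,y\in A$ are at distance at least $s/2$ from $\partial\cD$, and are either equal or at least $s/2$ apart. Then
\[
G_A(x,y)=\beta\left[\mathfrak g(x,y)+k\ind\{x=y\}\right]+O(\eps_{10}^{-4}\eps_{11}^{1/4}).
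\]
\end{lemma}

\begin{proof}
Optional stopping gives $G_A(x,y)=\EE^x[a(y-S_\sigma)]-a(y-x)$. By Lemma \ref{kernel}, it suffices to compare $\EE^x\log|S_\sigma-y|$ with $H_y(x)$.

By the Schauder estimates, $H_y$ extends to the plane with $|\nabla^iH_y|\le C\eps_{10}^{-4}n^{-i}$ for $i=1,2,3$. The step has mean zero and scalar covariance, so Taylor's theorem and \eqref{moment} give
\[
|\EE H_y(w+X)-H_y(w)|\le C\eps_{10}^{-4}n^{-2}\eps_{11},\qquad w\in A.
\]
Since $\EE^x\sigma\le Cn^2$, we get $\EE^xH_y(S_\sigma)=H_y(x)+O(\eps_{10}^{-4}\eps_{11})$.

Next, $H_y(S_\sigma)$ differs from $\log|S_\sigma-y|$ by at most $C\eps_{10}^{-4}|S_\sigma-S_{\sigma-1}|/n$. With $\rho=\eps_{11}^{1/4}n$, Wald's identity and \eqref{moment} give
\[
\EE^x|S_\sigma-S_{\sigma-1}|\le\rho+Cn^2\,\EE[|X|;|X|>\rho]\le\rho+\frac{Cn^2}{\rho\psi(\rho)}\le C\rho.\qedhere
\]
\end{proof}

\subsection{Random walks observed on a sparse net}

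Replacing $S$ by $bS$ lowers $k$ by $\log b$. Unless we say otherwise, we assume from now on that $S$ has been dilated so that
\begin{equation}\label{normal}
k<k^\circ .
\end{equation}
Let $V^\circ$ be the set of points of $s\Z^2\cap\cD$ at distance at least $s$ from $\partial\cD$. Let $J$ be the linear map that sends $(s,0)$ and $(0,s)$ to nearest points of $\Lambda$, and put $V=JV^\circ$. The map $J$ moves points of $\cD$ by at most $Cn/s$, which is much less than $s$.

Define $q>0$ by $k+1/(q\beta)=k^\circ$. Attach to each $v\in V$ a new vertex $v^*$, located at the same point of the plane, and let $V^*$ be the set of these vertices. Let $S^*$ be the chain that starts at $0^*$ and moves as $S$, with two exceptions. From $v\in V$ it moves to $v^*$ with probability $q/(1+q)$, and otherwise takes a step of $S$. From $v^*$ it returns to $v$. The loop-erasure of $S^*$ is $0^*$ followed by $\eta$.

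Let $Y$ be the skeleton of $S^*$ on $V^*$, and $Y^\circ$ the skeleton of $S^\circ$ on $V^\circ$. We identify $V^*$ with $V^\circ$.

\begin{prop}\label{net}
There is a coupling in which $Y=Y^\circ$ with probability at least $1-\eps_{10}^{100}$.
\end{prop}

\begin{proof}
The traces of $S^*$ on $V^*$ and of $S^\circ$ on $V^\circ$ are killed Markov chains. Call their transition matrices $P^*,P^\circ$ and their Green's matrices $G^*,G^\circ$. The matrix $G^\circ$ is the restriction of $G_{A^\circ}$ to $V^\circ$. Each visit of $S$ to $v$ produces on average $q$ visits to $v^*$, so $G^*=I+qG_A|_V$.

Put $G_1=G^*/(q\beta)$ and $G_2=G^\circ/\beta^\circ$. Applying $J$ to a pair of net points changes $\mathfrak g$ by $O(\eps_{10}^{-5}/n)$. By Lemma \ref{green} and the choice of $q$, every entry of $G_1-G_2$, including the diagonal ones, is $O(\eps_{10}^{-5}\eps_{11}^{1/4})$.

Use the operator norm on $\ell^\infty$. The matrices $G_1^{-1}=q\beta(I-P^*)$ and $G_2^{-1}=\beta^\circ(I-P^\circ)$ have bounded norms. Since the net has $O(\eps_{10}^{-2})$ points,
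\[
\|G_1^{-1}-G_2^{-1}\|=\|G_1^{-1}(G_2-G_1)G_2^{-1}\|\le C\eps_{10}^{-7}\eps_{11}^{1/4}.
\]
The continuous-time chains with generators $-G_1^{-1}$ and $-G_2^{-1}$ can thus be coupled so that they separate at a rate of at most this order. Their expected lifetimes are row sums of $G_1$ and $G_2$, which are $O(\ell\eps_{10}^{-2})$. If they never separate, they have the same loop-erasure. These loop-erasures have the laws of $Y$ and $Y^\circ$.
\end{proof}

\begin{lemma}\label{short}
With probability at least $1-\eps_9^{100}$, all excursions of $S^*$ from $V^*$ up to its exit from $\cD$ have diameter at most $r_9/2$. The same holds for $S^\circ$ and $V^\circ$.
\end{lemma}

\begin{proof}
By \eqref{basic} and \eqref{hit}, with overwhelming probability $\sigma\le n^2\ell^2$ and every excursion contains at most $t=\lceil s^2\ell^4\rceil$ steps of $S$. Put $\rho=r_9/12$. A walk that travels distance $3\rho$ either makes a step longer than $\rho$, or travels distance $\rho$ twice in succession. By the strong Markov property and Kolmogorov's inequality,
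\[
\PP\Big\{\max_{i\le2t}|S_i|>3\rho\Big\}\le2t\,\PP\{|X|>\rho\}+(Ct/\rho^2)^2 .
\]
Summing over the intervals $[it,(i+2)t]$ with $it\le n^2\ell^2$ gives at most $C\ell^C\eps_9^{-4}(\eps_{11}^{1/2}+\eps_{10}^2)$.
\end{proof}

\subsection{Hitting estimates for sparse sets}

A \emph{$\rho$-chain} is a subset of $\Z^2$ that can be listed so that consecutive points are at most $\rho$ apart. The first part of the next lemma uses the argument of \cite[Lemma 3.2]{Mas}.

\begin{lemma}\label{beurling}
Let $\sqrt n\le\rho\le r\le n$, and let $E$ be a $\rho$-chain of diameter at least $r$.
\begin{enumerate}
\item Start $S^\circ$ at a point $x$ within distance $\rho$ of $E$. With probability at least $1-C(\ell\rho/r)^c$, it hits $E$ before time $r^2$ and before leaving $B(x,r)$.
\item The loops of $S^\circ$ in $A^\circ$ that have diameter at least $r$, come within distance $\rho$ of $E$, and avoid $E$ have total measure at most $C\ell^C(n/r)^2(\rho/r)^c$.
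\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\ell\rho/r$ is small. For $10\ell\rho\le t\le r/10$, choose of the order of $t/\rho$ points of $E\cap B(x,t)$ whose distances from $x$ differ by at least $\rho$. Count the visits to these points before the walk leaves $B(x,4t)$. By the usual estimates for the Green's function of a disc, the mean is at least $ct/\rho$ from any point of $B(x,2t)$. It is at most $C(\ell+t/\rho)$ from any point at all. So from $B(x,2t)$ the walk hits $E$ before leaving $B(x,4t)$ with probability at least $c$.

Apply this successively to the values $t=4^i\cdot10\ell\rho$ that are at most $\sqrt{\ell\rho r}$. The walk leaves $B(x,4\sqrt{\ell\rho r})$ before time $r^2$ except with probability $C\ell\rho/r$, and (1) follows.

(2) Loops of diameter at least $r$ with fewer than $r^2/\ell^2$ steps have measure at most $Cn^4e^{-c\ell^2}$. Consider a loop of the stated kind with $t\ge r^2/\ell^2$ steps. At least a quarter of its cyclic shifts come within distance $\rho$ of $E$ by time $t/4$. Apply (1) at the first such time, with $r/(2\ell)$ in place of $r$, and apply \eqref{basic} to the second half of the loop. This bounds the measure of such loops by
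\[
|A^\circ|\cdot\frac4t\cdot C(\ell^2\rho/r)^c\cdot\frac Ct .
\]
Now sum over $t$.
\end{proof}

\section{Some results for loop-erased random walks}\label{lerw}

\subsection{A priori bounds on the length}

This subsection does not use \eqref{normal}, so it applies to $S^\circ$ as well.

Given a finite path, draw an arrow from each of its points, other than the terminal one, to the point that follows its last visit there. The arrows form the \emph{last-exit tree}. The branch from the initial point to the terminal point is the loop-erasure. Let $h(\omega)$ be the length of the longest branch of the last-exit tree of $\omega$, and put
\[
\lambda(r)=1+\EE\,h(S[0,\lfloor r^2\rfloor]).
\]

Last-visit times increase along a branch. The points of a branch whose last visit lies in $[t_1,t_2)$ have the same arrows in $\omega[t_1,t_2]$ as in $\omega$. Therefore
\begin{equation}\label{sub}
\text{a branch has at most $h(\omega[t_1,t_2])$ points last visited in }[t_1,t_2).
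\end{equation}
In particular, $h$ is subadditive under concatenation. Adding a step at the \emph{beginning} of a path adds at most a leaf to the tree, so it increases $h$ by $0$ or $1$. Hence $h(S[0,t])$ is stochastically increasing in $t$, and $\lambda$ is nondecreasing.

\begin{lemma}\label{tail}
With overwhelming probability, $h(S[t_1,t_2])\le\ell^2\lambda(\sqrt{t_2-t_1})$ for all $t_1\le t_2\le n^3$.
\end{lemma}

\begin{proof}
We use the standard argument for subadditive functionals, in reversed time. Let $h_t=h(S[0,t])$. If $h_t\ge i+j$, let $t'$ be the largest time with $h(S[t',t])=i$. Then $h(S[0,t'])\ge j$. The value of $t'$ is determined by the later increments, so
\[
\PP\{h_t\ge i+j\}\le\PP\{h_t\ge i\}\,\PP\{h_t\ge j\}.
\]
Markov's inequality now gives $\PP\{h_t\ge j\lceil2\lambda(\sqrt t)\rceil\}\le2^{-j}$.
\end{proof}

\begin{lemma}\label{occupation}
Let $\sqrt n\le r\le n$. With overwhelming probability, $\eta$ has at most $\ell^6\lambda(r)$ points in every disc of radius $r$, and at most $\ell^6\lambda(r)$ points within distance $r$ of $\partial\cD$. In particular, with overwhelming probability $|\eta|\le T:=\ell^7\lambda(n)$.
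\end{lemma}

\begin{proof}
Divide the first $n^3$ steps into blocks of $\lfloor r^2\rfloor$ steps. By \eqref{sub} and Lemma \ref{tail}, each block contributes at most $\ell^2\lambda(r)$ points to $\eta$.

A block that meets $B(x,r)$ ends in $B(x,2r)$ with conditional probability at least $c$. By \eqref{basic}, the expected number of such blocks is at most $C\ell$, from any starting point. From within distance $r$ of $\partial\cD$, the walk leaves $\cD$ in $r^2$ steps with probability at least $c$. So the expected number of blocks that meet this layer before time $\sigma$ is at most $C$. By the Markov property, both numbers have exponential tails on the scale of these bounds, and are at most $\ell^3$ with overwhelming probability. A covering argument handles all discs at once.
\end{proof}

We next bound $\lambda$ in terms of expected lengths. For $r,n\ge3$, put
\[
g(r)=\max_{|x|\le r-r/\log^{70}r}\EE^x|\LE(S[0,\sigma_{B(0,r)}])|,\qquad
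\bar g(n)=\sup_{3\le r\le n}(n/r)^{1/10}g(r).
\]
Note that $\bar g(r)\le(r/n)^{1/10}\bar g(n)$ for $r\le n$.

\begin{lemma}\label{height}
$\lambda(n)\le C\ell^{127}\bar g(n)$.
\end{lemma}

\begin{proof}
Let $\lambda_*(r)=\EE\,h(S[0,\sigma_{B(0,r)}])$. We first show that
\begin{equation}\label{h1}
\lambda(n)\le C\ell^3\sup_{1\le r\le n}\lambda_*(r).
\end{equation}
Cut $S[0,\lfloor n^2\rfloor]$ into pieces as follows. As long as the remaining time is at least $\ell^2$, take the largest $\rho\in\{1,2,4,\dots\}$ for which it is at least $\rho^2\ell^2$, and run the walk until it has moved distance $\rho$. With overwhelming probability no piece overruns the remaining time, and then fewer than $\ell^2$ steps are left over. A piece of radius $\rho$ lasts at least $c\rho^2$ steps with probability at least $1/2$. Hence the expected number of pieces of radius $\rho$ is at most $C\ell^2$. There are at most $C\ell$ radii, so subadditivity and the strong Markov property give \eqref{h1}.

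We next show that
\begin{equation}\label{h2}
\lambda_*(n)\le C\ell^{124}g(n)+\ell^2\lambda(n/\ell^{60}).
\end{equation}
Collapse the complement of $B(0,n)$ to a point $\partial$, from which the walk jumps to $0$. Consider the Aldous--Broder chain on spanning trees directed towards the current position. When the walk steps from $v$ to $w$, this chain adds the arrow $v\to w$ and removes the arrow out of $w$. It preserves the measure that weights a tree by the product of the transition probabilities of its arrows \cite{AT}. Observing it only at $\partial$ shows that the last-exit tree of $S[0,\sigma_{B(0,n)}]$ can be embedded in a random spanning tree rooted at $\partial$ with these weights.

Generate that tree by Wilson's algorithm \cite{Wil}. Begin with $C\ell^{124}$ points that are $10n/\ell^{62}$-dense in the disc and at distance at least $n/\ell^{62}$ from its boundary. The sum of the lengths of their branches has mean at most $C\ell^{124}g(n)$. Any other point is joined to these branches, or to $\partial$, by the loop-erasure of a walk. By \eqref{hit}, this walk lasts at most $(n/\ell^{60})^2$ steps with overwhelming probability. Lemma \ref{tail} and a union bound over the points give \eqref{h2}.

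Suppose that $\lambda_*(r)\le C_1(\log r)^{124}\bar g(r)$ for $3\le r\le n/2$. By \eqref{h1}, the last term of \eqref{h2} is at most $CC_1\ell^{129}\bar g(n/\ell^{60})\le CC_1\ell^{123}\bar g(n)$. For large $C_1$ and $n$, the assumed bound therefore holds at $n$ too. By induction it holds for all $n$, and \eqref{h1} finishes the proof.
\end{proof}

We also need to know that long steps do not make the LERW very short. The proof is a renormalization of the kind used for distances in long-range percolation \cite{Ber}.

\begin{lemma}\label{lower}
$g(n)\ge\Gr(n)\ge cn^{1/8}$.
\end{lemma}

\begin{proof}
A \emph{route} with $i$ steps is a sequence of times $t_1<\dots<t_i<n^3$ such that the step taken at each time ends where the step taken at the next time begins. If the walk leaves $B(0,n)$ by time $n^3$, the steps of the LERW form a route. Put $\rho_j=16^j\sqrt n$. Let $P_j$ be the supremum, over $z$ and over starting points, of the probability that some route with fewer than $2^j$ steps leads from $B(z,\rho_j)$ to $B(z,2\rho_j)^c$. Clearly $P_0=0$.

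By \eqref{basic} and \eqref{moment}, the probability that the walk makes a step of length at least $\rho_j$ from $B(z,2\rho_{j+1})$ by time $n^3$ is at most $C\ell/\psi(\sqrt n)$. Suppose there is no such step. Cover this disc by a bounded number of discs $B(z',\rho_j)$. A route counted in $P_{j+1}$ contains three successive routes, each leading from some $B(z',\rho_j)$ to $B(z',2\rho_j)^c$, because each of these moves at most $4\rho_j$. Two of the three have fewer than $2^j$ steps. By the strong Markov property,
\[
P_{j+1}\le C\ell/\psi(\sqrt n)+CP_j^2 .
\]
Hence $\sup_jP_j\to0$ as $n\to\infty$. Take the largest $j$ with $2\rho_j\le n$.
\end{proof}

\subsection{Quasi-loops}

A \emph{$(\rho,r)$-quasi-loop} is a subpath of diameter more than $r$ whose endpoints are at most $\rho$ apart. We adapt to the skeleton an argument of Schramm \cite{Sch} and Kozma \cite{Koz}.

\begin{lemma}\label{quasi}
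For $1\le j\le8$, the probability that $Y^\circ$ has a $(100r_{j+1},r_j/100)$-quasi-loop is at most $\eps_j^{100}$.
\end{lemma}

\begin{proof}
Put $\rho=100r_{j+1}$, $r=r_j/100$, $d=\sqrt{\rho r}$ and $t_l=l\lceil r^2/\ell^3\rceil$. By Lemma \ref{short} and the Beurling estimate, the following hold outside an event of probability $C\eps_9^{100}+C(d/r)^{1/2}$.
\begin{itemize}
\item We have $\sigma\le n^2\ell^2$, and each $S^\circ[t_l,t_{l+1}]$ with $t_l\le n^2\ell^2$ has diameter at most $r/100$.
\item Consecutive points of $Y^\circ$ are at most $\rho$ apart.
\item After first coming within distance $2d$ of $\partial\cD$, the walk leaves $\cD$ before it moves distance $r/100$.
\end{itemize}
For each $l$, loop-erase the trace of $S^\circ[0,t_{l+1}]$ on $V^\circ$. Let $E_l$ consist of the points of the result that are not visited during $(t_l,t_{l+1}]$. This set is determined at time $t_{l+1}$.

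Write $Y^\circ=[y_0,y_1,\dots]$, and let $\tau_0<\tau_1<\cdots$ be the times of the last visits to these points. A quasi-loop gives $i<i'<i''$ with $|y_i-y_{i''}|\le\rho$ and $|y_i-y_{i'}|>r/2$. Choose $l$ with $t_l<\tau_{i'}\le t_{l+1}$. Then $\tau_i\le t_l$ and $\tau_{i''}>t_{l+1}$. The loop-erasure at time $t_{l+1}$ begins with $y_0,\dots,y_{i'}$, and its later points are visited after $\tau_{i'}$. So $E_l$ is the initial part of $Y^\circ$ whose last visits occur by time $t_l$.

This set is a $\rho$-chain containing $y_i$. The next point of $Y^\circ$ is within $r/100$ of $y_{i'}$, so $E_l$ has diameter at least $r/4$. It lies at distance at least $2d$ from $\partial\cD$, because the walk later travels from $y_{i'}$ to $y_{i''}$. After time $t_{l+1}$, the walk comes within distance $\rho$ of $E_l$ but does not hit it before time $\sigma$. For fixed $l$, the strong Markov property and Lemma \ref{beurling}(1) bound the probability of this by $C(\ell\rho/d)^c$. There are at most $C\ell^5\eps_j^{-2}$ values of $l$.
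\end{proof}

Suppose that a path has skeleton $Y^\circ$, that its excursions have diameter at most $r_9$, and that $Y^\circ$ has no quasi-loop as in the lemma. Then
\begin{equation}\label{inherit}
\text{no path obtained from it by deleting loops has a $(50r_{j+1},r_j/50)$-quasi-loop.}
\end{equation}
In particular, by Lemmas \ref{erase} and \ref{short}, $\eta^\circ$ has such a quasi-loop with probability at most $2\eps_j^{100}$.

\subsection{A local coupling of the two loop-erased walks}

From now on we locate a point $x\in\Lambda$ at $J^{-1}x$. This moves points of $\cD$ by less than $s$, and it changes distances by a factor $1+O(1/s)$. With this convention the two nets coincide, and both lattices are invariant under translation by $s\Z^2$.

Let $R$ be a multiple of $s$ nearest to $r_6$, and fix $z_0\in s\Z^2$. Tile the plane by the \emph{cells}
\[
Q_z=z+[-R/2,R/2)^2,\qquad z\in z_0+R\Z^2 .
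\]
For $i=1,2,3$, let $Q_z^i$ be the square obtained by moving the sides of $Q_z$ inwards by $10ir_7$. Let $\cZ$ be the set of centres $z$ with $B(z,2r_3)\subset\cD\setminus\{0\}$.

A \emph{strand at $z$} is a self-avoiding nearest neighbour path in $\Z^2$ that meets $Q_z^1$, has its two endpoints outside $B(z,2R)$, and has all its other points inside. For $z\in\cZ$, every visit of $\eta^\circ$ to $Q_z^1$ lies on exactly one subpath of $\eta^\circ$ that is a strand at $z$.

\begin{prop}\label{couple}
There are probability measures $\cL_\zeta$ on $[0,T]$, indexed by the strands at $0$ and depending only on $S$, $\psi$ and $n$, with the following property. For every domain of size $n$ and every $z_0$, one can couple $\eta$, $\eta^\circ$ and random variables $N(z,\zeta)$, one for each $z\in\cZ$ and each strand $\zeta$ of $\eta^\circ$ at $z$, so that:
\begin{enumerate}
\item Given $\eta^\circ$, the $N(z,\zeta)$ are independent, with laws $\cL_{\zeta-z}$.
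\item With probability at least $1-C\eps_6^{100}$, the paths $\eta$ and $\eta^\circ$ can be parametrized to stay within distance $r_8$ of each other, and
\[
|\eta\cap Q_z^3|=N_z:=\sum_\zeta N(z,\zeta)\qquad\text{for all }z\in\cZ .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the two paths.} Couple $Y$ and $Y^\circ$ as in Proposition \ref{net}. Fill them in with conditionally independent excursions, to obtain $\omega$ and $\omega^\circ$ with laws $\mu_{V^*}$ and $\mu_{V^\circ}$.

To $\omega$ we first apply $\Er_v$ for the points of the squares $Q_z^2$, $z\in\cZ$, in lexicographic order, and then for all other points. By Lemma \ref{erase}, this gives $\eta$. For $\omega^\circ$ we work in the opposite order. With $W=\bigcup_{z\in\cZ}Q_z^1$, put
\[
\wt\eta=\Er_{A^\circ\setminus W}\omega^\circ,\qquad\eta^\circ=\Er_W\wt\eta .
\]
Then $\wt\eta$ has law $\mu_{V'}$, where $V'=V^\circ\cup(A^\circ\setminus W)$, and $\eta^\circ$ has law $\mu_{A^\circ}$.

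Call the outcome \emph{good} if $Y=Y^\circ$, all excursions of $\omega$ and $\omega^\circ$ have diameter at most $r_9$, the quasi-loops of Lemma \ref{quasi} are absent for $j=6$ and $j=8$, and $|\eta|\le T$. This has probability at least $1-C\eps_6^{100}$. For a good outcome, \eqref{inherit} shows that every closed subpath of $\omega$ or $\omega^\circ$ has diameter at most $r_8/50$. Each LERW is obtained by collapsing disjoint closed subpaths, so $\eta$ and $\eta^\circ$ can be parametrized to stay within distance $r_8$. Also by \eqref{inherit}, $\eta^\circ$ is \emph{separated}, in the following sense: for each strand $\zeta$ at $z\in\cZ$, every point of $\eta^\circ$ within distance $50r_7$ of $\zeta\cap Q_z^1$ belongs to $\zeta$.

\medskip
\emph{Step 2: the law of $\wt\eta$ given $\eta^\circ$.} Let $\zeta$ be a strand at $z$, and put $V_z=s\Z^2\cup(\Z^2\setminus Q_z^1)$. A \emph{refinement} of $\zeta$ is a path $\wt\zeta$, obtained by inserting loops of diameter at most $r_8$ at points of $\zeta\cap Q_z^1$, such that
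\begin{itemize}
\item $\wt\zeta$ is $V_z$-simple and $\Er_{Q_z^1}\wt\zeta=\zeta$;
\item every subpath of $\wt\zeta$ of diameter more than $r_8$ meets $V_z$.
\end{itemize}
For a good outcome, $\wt\eta$ is obtained from $\eta^\circ$ by refining every strand at every $z\in\cZ$. The last condition holds because a subpath of $\wt\eta$ inside $W$ is a subpath of $\omega^\circ$.

Conversely, fix a separated path $\eta^\circ$, and choose any refinements of its strands. The $2r_7$-neighbourhoods of the sets $\zeta\cap Q_z^1$ are disjoint. Each lies in its own cell, meets $\eta^\circ$ only in $\zeta$, and contains the loops inserted into $\zeta$. So making all the insertions gives a $V'$-simple path $\wt\eta$ with $\Er_W\wt\eta=\eta^\circ$, and different choices give different paths. By \eqref{F} and \eqref{mu}, the conditional probability of $\wt\eta$ given $\eta^\circ$ is
\[
\prod_{z,\zeta}\frac{p(\wt\zeta)}{p(\zeta)}\cdot
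\exp\Big(m\{l\subset A^\circ:l\text{ meets }\wt\eta\cap V'\}-m\{l\subset A^\circ:l\text{ meets }\eta^\circ\}\Big).
\]

Only loops that meet exactly one of the two sets contribute to the exponent. Both sets are $2r_8$-chains, and each lies within distance $2r_8$ of the other. By Lemma \ref{beurling}(2), loops of diameter at least $r_7$ contribute $O(\eps_7^{100})$. A smaller loop that contributes lies in one of the above neighbourhoods, where the two sets coincide with $\wt\zeta\cap V_z$ and $\zeta$. Hence the conditional probability equals
\[
\left[1+O(\eps_7^{100})\right]\prod_{z,\zeta}\mathsf w(\zeta-z,\wt\zeta-z),
\]
with weights $\mathsf w$ that do not depend on $\cD$ or $z_0$. They are summable over $\wt\zeta$, since the inserted loops stay in a finite set.

Thus, given $\eta^\circ$ and given that $\wt\eta$ is of this form, the refinements are within total variation distance $C\eps_7^{100}$ of independent refinements with laws proportional to $\mathsf w$.

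\medskip
\emph{Step 3: counting the points of $\eta$.} We define $\cL_{\zeta-z}$ by the following experiment. Choose a refinement $\wt\zeta$ with probability proportional to $\mathsf w$. Consider the pairs $v,v'$ of consecutive net points on $\wt\zeta$ with $v$ within distance $r_7$ of $Q_z^2$. For each pair, sample an independent excursion of $S^*$ from $v^*$ to $v'^*$, conditioned to have diameter at most $r_9$. Concatenate the traces of these excursions on $Q_z^2$, and apply $\Er_{Q_z^2}$. The result of the experiment is the number of remaining points in $Q_z^3$, truncated at $T$. If one of the choices is impossible, the result is $0$. By translation invariance, this law depends on $(z,\zeta)$ only through $\zeta-z$. It does not involve $\cD$.

Now consider a good outcome. Erasures at points outside $Q_z^2$ delete loops too small to reach $Q_z^3$, and those made in other cells do not reach $Q_z^2$. So $\eta\cap Q_z^3$ can be computed by applying $\Er_{Q_z^2}$ to the trace of $\omega$ on $Q_z^2$.

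That trace comes from the steps of the skeleton that start within distance $r_7$ of $Q_z^2$. The corresponding excursions of $\omega^\circ$ lie deep inside $Q_z^1$, so they are left intact in $\wt\eta$. These steps are therefore exactly the pairs $v,v'$ read off from the refinements. By separation, the excursions of $\omega$ that belong to different strands are disjoint, so the erasure acts on each strand separately. Hence $|\eta\cap Q_z^3|$ is the sum over strands of the counts in the experiment, computed from the actual refinements and excursions. The truncation has no effect, since $|\eta|\le T$.

Given $Y$ and $\omega^\circ$, the excursions of $\omega$ are independent. We can condition them to have diameter at most $r_9$ by resampling the longer ones, and this changes nothing for a good outcome. Together with Step 2, this shows that the joint law of $\eta^\circ$ and the counts is within total variation distance $C\eps_6^{100}$ of the law described in (1). An optimal coupling of the counts, conditionally on $\eta^\circ$, provides the variables $N(z,\zeta)$.
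\end{proof}

\subsection{The distribution of strands}

For a nonnegative function $f$ on the strands at $0$, let $\Sigma_z(f)=\sum_\zeta f(\zeta-z)$, where the sum is over the strands of $\eta^\circ$ at $z$. Let $\cG$ be the event that $\eta^\circ$ has no $(50r_5,r_4/50)$-quasi-loop. Recall that $\PP(\cG^c)\le2\eps_4^{100}$.

\begin{prop}\label{mix}
There is a finite measure $\nu$ on the strands at $0$, depending only on $R$ and $r_7$ and charging a strand through $0$, with the following property. Let $f_1,f_2\ge0$ satisfy $\nu(f_1)=\nu(f_2)$. Let $z\in\cZ$, and let $U\ge0$ be a function of the steps of $\eta^\circ$ outside $B(z,r_3)$. Then
\[
\EE[\Sigma_z(f_1)U;\cG]\le(1+C\eps_3^{100})\,\EE[\Sigma_z(f_2)U].
\]
\end{prop}

\begin{proof}
If $\eta^\circ$ has a strand at $z$, write $\eta^\circ=\xi^1\oplus\gamma\oplus\xi^2$, where $\gamma$ runs from the first point $x$ of $\eta^\circ$ in $B(z,r_5)$ to the last such point $y$. Put $\xi=(\xi^1,\xi^2)$ and $A'=A^\circ\setminus(\xi^1\cup\xi^2)$. Given $\xi$, the path $\gamma$ can be any self-avoiding path from $x$ to $y$ through $A'$. By \eqref{mu}, the whole path has probability $w_\xi\,p(\gamma)F_\gamma(A')$, where $w_\xi$ depends only on $\xi$.

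Let $A''$ be the component of $z$ in $A'\cap B(z,r_3)$. It contains $B(z,r_5-1)$. It is simply connected, because both $\xi^1$ and $\xi^2$ leave $B(z,r_3)$. On $\cG$, the path $\gamma$ stays in $B(z,r_4)$, and so it runs through $A''$. A loop in $A'$ that meets such a $\gamma$ and leaves $A''$ has diameter at least $r_3/2$. It also comes within distance $2r_4$ of $\xi^2$ and avoids $\xi^2$. By Lemma \ref{beurling}(2),
\[
F_\gamma(A')\le(1+C\eps_3^{100})F_\gamma(A'')\qquad\text{on }\cG .
\]
On the other hand, every $\gamma$ through $A''$ satisfies $F_\gamma(A'')\le F_\gamma(A')$, and for such paths $U$ is a function of $\xi$.

Let $Z_\xi(\zeta)$ be the sum of $p(\gamma)F_\gamma(A'')$ over the paths $\gamma$ through $A''$ that contain $\zeta$, and put
\[
\Xi(f)=\sum_\xi w_\xi\,U(\xi)\sum_\zeta f(\zeta-z)Z_\xi(\zeta).
\]
We have shown that
\[
\EE[\Sigma_z(f_1)U;\cG]\le(1+C\eps_3^{100})\,\Xi(f_1),\qquad\Xi(f_2)\le\EE[\Sigma_z(f_2)U].
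\]
It therefore suffices to find $\nu$ such that
\begin{equation}\label{factor}
Z_\xi(\zeta)=Z_\xi([z])\,\nu(\zeta-z)\left[1+O(\eps_5^{100})\right],
\end{equation}
where $[z]$ is the path with the single point $z$.

For any $v\in\zeta\cap Q_z^1$, Theorem \ref{twosided}, centred at $v$, gives
\[
Z_\xi(\zeta)=Z_\xi([v])\,\hat p(\zeta-v)\left[1+O(\eps_5^{100})\right].
\]
Let $\zeta_v$ be a strand through both $v$ and $z$ that consists of one horizontal and one vertical segment, chosen as a function of $v-z$. The numbers $\hat p(\zeta_v-v)$ and $\hat p(\zeta_v-z)$ are positive, as one sees by applying Theorem \ref{twosided} in a large disc. Applying the last display to $\zeta_v$, once at $v$ and once at $z$, compares $Z_\xi([v])$ with $Z_\xi([z])$. So \eqref{factor} holds with
\[
\nu(\zeta-z)=\hat p(\zeta-v)\,\hat p(\zeta_v-z)/\hat p(\zeta_v-v),
\]
where $v$ is the first point of $\zeta$ in $Q_z^1$.
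\end{proof}

\section{The growth asymptotics}\label{growth}

\subsection{Comparing the expected lengths}

Let $f(\zeta)$ be the mean of $\cL_\zeta$, let $f^\circ(\zeta)=|\zeta\cap Q_0^3|$, and define
\[
\kappa_n=\nu(f)/\nu(f^\circ).
\]
This number does not depend on $D$, $\cD$ or $z_0$.

\begin{prop}\label{compare}
For every smooth domain $D$, all large $n$, and every domain $\cD$ of size $n$,
\[
\big|\,\EE|\eta|-\kappa_n\EE|\eta^\circ|\,\big|\le\eps_1^2\,\bar g(n).
\]
\end{prop}

\begin{proof}
Put $\Theta=\ell^{140}(\bar g(n)+\kappa_nn^{5/4})$. By Lemma \ref{height}, applied to both walks, and by Theorem \ref{srwlength},
\begin{equation}\label{Theta}
\ell^7\big(\lambda(r)+\kappa_n\lambda^\circ(r)\big)\le(r/n)^{1/10}\,\Theta,\qquad\sqrt n\le r\le n .
\end{equation}

A given point lies in a margin $Q_z\setminus Q_z^3$ for at most a fraction $Cr_7/r_6$ of the choices of $z_0$ modulo $R\Z^2$. We can therefore choose $z_0$ so that the margins contribute at most $C(r_7/r_6)\Theta$ to $\EE[|\eta|+\kappa_n|\eta^\circ|]$. Points in cells with $z\notin\cZ$ are within distance $4r_3$ of $\partial\cD\cup\{0\}$. By Lemma \ref{occupation} and \eqref{Theta}, they contribute at most $C\eps_3^{1/10}\Theta$.

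Use the coupling of Proposition \ref{couple}, and put
\[
N_z^\circ=\kappa_n|\eta^\circ\cap Q_z^3|,\qquad\cN=\sum_{z\in\cZ}(N_z+N_z^\circ).
\]
Outside an exceptional event of probability $C\eps_6^{100}$, the conclusions of Proposition \ref{couple}(2) and Lemma \ref{occupation} hold, and then $\cN\le\Theta$.

To control the exceptional event, note that from outside $B(z,2R)$ the walk $S^\circ$ leaves $\cD$ before hitting $Q_z$ with probability at least $c/\ell$. So with overwhelming probability there are at most $\ell^3$ strands at each $z$, and then $\cN\le\eps_6^{-3}\Theta$. Always $\cN\le Cn^2\Theta$. The exceptional event therefore contributes at most $\eps_6^{90}\Theta^i$ to $\EE[\cN^i]$ for $i=1,2$. Writing $Q=\bigcup_{z\in\cZ}Q_z^3$, we conclude that
\begin{equation}\label{rest}
\EE\Big[\sum_{z\in\cZ}\big||\eta\cap Q_z^3|-N_z\big|+|\eta\setminus Q|+\kappa_n|\eta^\circ\setminus Q|\Big]\le C\eps_3^{1/10}\Theta .
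\end{equation}

We have $\EE[N_z\mid\eta^\circ]=\Sigma_z(f)$ and $N_z^\circ=\Sigma_z(\kappa_nf^\circ)$. Apply Proposition \ref{mix} to $f$ and $\kappa_nf^\circ$ in both orders. For $U$ as in that proposition, this gives
\begin{equation}\label{key}
\big|\EE[(N_z-N_z^\circ)U]\big|\le\EE\big[(N_z+N_z^\circ)\,U\,(C\eps_3^{100}+\ind_{\cG^c})\big].
\end{equation}
Take $U=1$, sum over $z$, and use \eqref{rest}. The result is
\[
\big|\,\EE|\eta|-\kappa_n\EE|\eta^\circ|\,\big|\le C\eps_3^{1/10}\Theta\le\eps_2^{100}\big(\bar g(n)+\kappa_nn^{5/4}\big).
\]
For $\cD=B(0,n)$, this and the lower bound in Theorem \ref{srwlength} give $\kappa_nn^{5/4}\le C\bar g(n)$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{The ratio converges.} Put $K=K(n)=1/\eps_1$ and $b(n)=n^{-5/4}\bar g(n)$. For $n\le t\le2n$, the translated discs in the definition of $g(t)$ are domains of size $n$. So Proposition \ref{compare} and Theorem \ref{srwlength} give
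\begin{align}
\left|\frac{\Gr_D(t)}{\Gr_D^\circ(t)}-\kappa_n\right|&\le CK^{-2}b(n),\label{ra}\\
n^{-5/4}g(t)&\le C\kappa_n+K^{-2}b(n).\label{rb}
\end{align}
By Lemma \ref{lower}, $r^{-1/10}g(r)\to\infty$. Hence there are arbitrarily large $n_0$ with $\bar g(n_0)\le2g(n_0)$. Fix one. We claim that
\begin{equation}\label{induct}
b(n)\le K(n)\kappa_n\qquad\text{for }n=n_0,2n_0,4n_0,\dots.
\end{equation}

For $n=n_0$, this follows from \eqref{rb} with $t=n_0$. In particular $\kappa_{n_0}>0$. Suppose that it holds for $n$. By \eqref{rb} and the definition of $\bar g$,
\[
b(2n)\le2^{1/10-5/4}K\kappa_n\le\tfrac12K\kappa_n .
\]
Now use \eqref{ra} for the unit disc with $t=2n$, once at scale $n$ and once at scale $2n$. This gives
\[
\kappa_{2n}=\kappa_n\left[1+O(1/K)\right],
\]
and so \eqref{induct} holds for $2n$.

For both choices of $\psi$ we have $\sum_{j\ge0}1/K(2^jn)\le CK(n)^{-1/2}$. So along our sequence $\kappa_n$ converges, at this rate, to a limit $\kappa\in(0,\infty)$. By \eqref{ra} and \eqref{induct}, for every smooth $D$ and all large real $n$,
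\begin{equation}\label{ratio}
\Gr_D(n)=\kappa\,\Gr_D^\circ(n)\left[1+O(\eps_1^{1/2})\right].
\end{equation}
From \eqref{rb} and then \eqref{ra} we also obtain, for all large $n$,
\begin{equation}\label{after}
\bar g(n)\le Cn^{5/4},\qquad\kappa_n=\kappa+O(\eps_1^{1/2}).
\end{equation}
Set $u=M^{-10}/20$, so that $\eps_1^{1/20}=\psi(n)^{-u}$.

\medskip
\emph{Simple random walk.} For any $a>1$, the walk $aS^\circ$ satisfies \eqref{normal}, and we may take $\psi(r)=1+r$. Put $\phi(n)=n^{-5/4}\Gr_D^\circ(n)$. Then \eqref{ratio} says that
\[
\phi(n/a)=c_a\,\phi(n)\left[1+O(n^{-u})\right],
\]
with $c_a$ independent of $D$. For the disc, $\phi$ is bounded away from $0$ and $\infty$ by Theorem \ref{srwlength}, so $c_a=1$.

Taking $a=2$ shows that $\phi_\infty(n)=\lim_j\phi(2^jn)$ exists, is positive, and equals $\phi(n)[1+O(n^{-u})]$. Taking a general $a$ shows that $\phi_\infty(n/a)=\phi_\infty(n)$. Thus $\phi_\infty$ is a constant, which we call $\Phi(D)$, and
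\begin{equation}\label{srw}
\Gr_D^\circ(n)=\Phi(D)\,n^{5/4}\left[1+O(n^{-u})\right].
\end{equation}
Clearly $\Phi(aD)=a^{5/4}\Phi(D)$.

\medskip
\emph{General walks.} Let $S$ be any walk as in the theorem. For large $a$, the walk $a\Gamma^{-1/2}S$ has scalar covariance and satisfies \eqref{normal}. Apply \eqref{ratio} and \eqref{srw} to this walk and the domain $a\Gamma^{-1/2}D$. \qed

\subsection{Proof of Theorem \ref{natural}}

Assume first that \eqref{normal} holds. We use the coupling and the notation of the proof of Proposition \ref{compare}, with $\cD=nD$. By \eqref{after}, $\Theta\le C\ell^{140}n^{5/4}$.

Put $\Delta_z=N_z-N_z^\circ$. For $\cZ'\subset\cZ$, expand $\EE[(\sum_{z\in\cZ'}\Delta_z)^2]$ as a sum over pairs $z,z'$. By Lemma \ref{occupation} and \eqref{Theta}, the pairs with $|z-z'|\le2r_3$ contribute at most $C\eps_3^{1/10}\Theta^2$. For the other pairs, $N_{z'}^\circ$ and $\EE[N_{z'}\mid\eta^\circ]$ are functions of the steps of $\eta^\circ$ outside $B(z,r_3)$. By conditional independence, \eqref{key} holds with $U=N_{z'}$ as well as with $U=N_{z'}^\circ$. These pairs therefore contribute at most
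\[
\EE\big[\cN^2(C\eps_3^{100}+\ind_{\cG^c})\big]\le C\eps_3^{100}\Theta^2 .
\]
Hence $\EE|\sum_{z\in\cZ'}\Delta_z|\le C\eps_3^{1/20}\Theta$.

Group the cells into square blocks $B$ of side between $r_2$ and $2r_2$. There are $O(\eps_2^{-2})$ blocks that meet $\cD$. By the last bound, \eqref{rest} and Markov's inequality, with probability at least $1-\eps_2$,
\begin{equation}\label{blocks}
\sum_B\big|\,|\eta\cap B|-\kappa_n|\eta^\circ\cap B|\,\big|\le\eps_2\Theta .
\end{equation}
Outside a further event of probability $C\eps_1^{100}$, the following also hold. There is an increasing bijection $\theta$ with $\sup_t|\eta(\theta(t))-\eta^\circ(t)|\le2r_8$. The path $\eta^\circ$ has no $(50r_2,r_1/50)$-quasi-loop. The conclusions of Lemma \ref{occupation} hold for both paths with $r=r_1$.

Fix $t$, and consider the union of the blocks within distance $r_2$ of $\eta^\circ[0,t]$. It contains $\eta^\circ[0,t]$ and $\eta[0,\theta(t)]$. Since there is no quasi-loop, every later point of either path in this union lies within distance $r_1$ of $\eta^\circ(t)$. By \eqref{Theta} and \eqref{blocks},
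\[
|\theta(t)-\kappa_nt|\le C\eps_1^{1/10}\Theta .
\]
By \eqref{after}, we may replace $\kappa_n$ by $\kappa$. Since $\ell\le\eps_1^{-1/M}$, the right-hand side is at most $C\eps_1^{1/20}n^{5/4}$. This proves the theorem under \eqref{normal}.

In general, choose $a$ so large that both $aS$ and $aS^\circ$ satisfy \eqref{normal}. Couple the LERW of each of them in $anD$ with the same LERW of $S^\circ$ in $anD$, and compose the two reparametrizations. \qed

\end{document}
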